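\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\B{\mathbb B}
\def\Om{\Omega}
\def\e{\varepsilon}
\def\z{\zeta}
\def\p{\partial}
\def\Lev{\mathcal L}
\def\bd{{\rm b}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Levi flat graphs with arbitrary complex points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Om\subset\C^{n-1}\times\R$, $n\ge3$, be a bounded domain such that $\Om\times i\R$ is strongly pseudoconvex, and let $S$ be the graph of a smooth function on $\bd\Om$. We prove that $S$ bounds a Levi flat graph, smooth over all of $\overline\Om$, if and only if $S$ is nowhere minimal at its CR points. Nothing is assumed about the complex points or the CR orbits of $S$.

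The main step is local: a smooth nowhere minimal submanifold of codimension $2$ bounds a smooth Levi flat hypersurface near every flat complex point whose Hermitian form has two eigenvalues of the same sign.
\end{abstract}

\maketitle

\section{Introduction}

Whether a real submanifold $S\subset\C^n$ of codimension $2$ bounds a Levi flat hypersurface is a classical question when $n=2$ (cf.\ \cite{Bi,BG,KW1,Shc}). For $n\ge3$ the problem is overdetermined, since $S$ has to be nowhere minimal at its CR points. Dolbeault, Tomassini and Zaitsev \cite{DTZ1} found a possibly singular solution under further conditions, the main one being that $S$ has complex points and all of them are elliptic. In \cite{DTZ2} they showed that, if such an $S$ is a graph over the boundary of a strongly convex domain, the solution is a Lipschitz graph which is smooth except possibly at the two complex points.

Smoothness at those points was established by Fang, Huang, Yin and Zhou \cite{FHYZ}. Their theorem covers compact nowhere minimal submanifolds of strongly pseudoconvex boundaries whose complex points are exactly two elliptic ones. Beyond the elliptic case, Dolbeault \cite{Do} studied certain configurations of special hyperbolic points with compact orbits. Lebl, Noell and Ravisankar \cite{LNR2} treated real-analytic CR images of hypersurfaces of $\C^{n-1}\times\R$.

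Here we solve the problem for graphs with no condition other than the necessary one. Let $\Om\subset\C^{n-1}_z\times\R_u$, $n\ge3$, be a bounded domain with smooth boundary such that $\Om\times i\R_v$ is strongly pseudoconvex, and let $S$ be the graph of a smooth function $g\colon\bd\Om\to\R_v$. We prove (cf.\ Theorem \ref{MAIN}) that
\begin{itemize}
\item[i)] $g$ extends to a function $f\in C^\infty(\overline\Om)$ with Levi flat graph if and only if $S$ is nowhere minimal at its CR points;
\item[ii)] $f$ is the only continuous extension of $g$ whose graph over $\Om$ is a union of complex hypersurfaces, and such an extension exists only in this case;
\item[iii)] $f$ is real-analytic on $\overline\Om$ if $\bd\Om$ and $g$ are real-analytic.
\end{itemize}
The complex points may be hyperbolic, parabolic, non-isolated or absent. The CR orbits may be non-compact, so that the Harvey--Lawson theorem is not available. Strong pseudoconvexity cannot be weakened to pseudoconvexity (Example \ref{weak}).

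The proof rests on a local result (Theorem \ref{LOCAL}): a smooth nowhere minimal $S$ bounds a smooth Levi flat hypersurface near each flat complex point whose Hermitian form has two eigenvalues of the same sign. This includes all non-degenerate complex points when $n\ge4$, and the condition on the eigenvalues cannot be dropped (Example \ref{oneone}). For real-analytic $S$ the non-degenerate case is due to Huang and Yin \cite{HY} and Fang and Huang \cite{FH}. Its smooth counterpart is recorded as open in \cite{FHYZ}, where elliptic points are settled (see also \cite{Bu}). The same eigenvalue condition appears in \cite{LNR1}, for the extension of CR functions from hypersurfaces of $\C^{n-1}\times\R$ at points with non-degenerate quadratic part.

As in \cite{HY,FH}, we slice $S$ along an elliptic direction and collect the Bishop discs of the slices. The difficulty is to show that their boundaries lie in CR orbits, because the orbits are neither compact nor simply connected and could spiral. We rescale, as is done at elliptic points in \cite{DTZ1,FHYZ}, and exclude the spiralling by a finite form of Kerner's theorem \cite{Ke} on envelopes of holomorphy of coverings. A Hartogs type argument then carries the solution from a neighbourhood of $\bd\Om$ to all of $\Om$.

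The global problem for submanifolds that are not graphs is not treated here. Thus the global theorem of \cite{FHYZ} and ours do not contain one another.

\section{Preliminaries}

Throughout, $m=n-1\ge2$, the coordinates in $\C^n$ are $(z,w)\in\C^m\times\C$ with $w=u+iv$, and smooth means $C^\infty$. For a real or complex function $F$ we write $\Lev F(X)=\sum F_{j\bar k}X_j\overline X_k$.

\subsection{Remarks about CR orbits}
Let $S\subset\C^n$ be a smooth submanifold of real codimension $2$. A point $p\in S$ is \emph{complex} if $T_pS$ is a complex hyperplane, and is a \emph{CR point} otherwise. We call $S$ \emph{nowhere minimal} if through each CR point there passes a submanifold $O\subset S$ of positive codimension whose tangent spaces contain the complex tangent spaces $T^cS$.

Near any of its points $S$ is a graph $w=F(z)$ in suitable affine coordinates, and we use $z$ as a coordinate on $S$. Then $T^cS=\ker\bar\p F$ and $T^{1,0}S=\{X:\overline XF=0\}$, and the complex points are the zeros of $\bar\p F$. If $S\subset\{\rho=0\}$, differentiating $\rho(z,F(z))=0$ twice gives
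\begin{equation}\label{levi}
\Lev\rho(X,XF)+2\Re\big(\rho_w\,\Lev F(X)\big)=0,\qquad X\in T^{1,0}S.
\end{equation}
So if $S$ lies in a strongly pseudoconvex hypersurface, then
\begin{equation}\label{def}
\Lev F(X)\ne0\quad\text{for all }X\in T^{1,0}S,\ X\neq0.
\end{equation}

\begin{lemma}\label{orbits}
Let $S=\{w=F(z)\}$ be nowhere minimal, have no complex points and satisfy \eqref{def}. Let $L$ be a nowhere vanishing section of $T^{1,0}S$. Then the form
$$\theta=\Re\big(\bar\p F/\Lev F(L)\big)$$
is integrable. Its leaves, the \emph{CR orbits}, are strongly pseudoconvex hypersurfaces of $\C^m$, and $F$ is a CR function on each of them.
\end{lemma}

\begin{proof}
By Cartan's formula $\bar\p F(i[L,\overline L])=-i\Lev F(L)\neq0$. Hence $\ker\theta=T^cS\oplus\R\, i[L,\overline L]$. A submanifold $O$ as above is tangent to both summands, so it is an integral hypersurface of $\theta$. Since one passes through every point, $\theta$ is integrable.

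A local first integral $\nu$ satisfies $\bar\p\nu=\kappa\,\bar\p F/\Lev F(L)$ with $\kappa$ real and nonzero. Therefore $F$ is CR on the leaves, and $\Lev\nu(X)=\kappa\,\Lev F(X)/\Lev F(L)\ne0$ for $0\ne X\in T^{1,0}S$.
\end{proof}

\subsection{Known results}
An analytic disc is \emph{attached} to $S$ if it is continuous up to its boundary and this boundary lies in $S$. We begin with Lewy's extension theorem with a parameter (\cite{HT}; see also \cite[Theorem 1.1 and Section 3]{LNR1}).

\begin{theorem}\label{lewy}
Let $\nu$ be a smooth real function near $0\in\C^m$ with $d\nu\ne0$ and with $\Lev\nu>0$ on the complex tangent spaces of its level sets. Let $F$ be smooth and CR on these level sets. Then on a neighbourhood of $(0,\nu(0))$ in $\{(z,t):\nu(z)\le t\}$ there is a smooth function $\phi(z,t)$, holomorphic in $z$, with $\phi(z,\nu(z))=F(z)$. The points of $\{\nu<t\}$ near $0$ lie on small analytic discs attached to $\{\nu=t\}$, on which $\phi(\cdot,t)$ is holomorphic. The neighbourhood depends only on $\nu$ and on the domain of $F$, and can be kept fixed under small perturbations of $\nu$. If $\nu$ and $F$ are real-analytic, so is $\phi$.
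\end{theorem}

Next we need the solution of Bishop's problem by Kenig and Webster \cite{KW1,KW2} and Huang \cite{Hu}, in the following form. Write $z=(z_1,z')$.

\begin{theorem}\label{bishop}
Let $S=\{w=F(z)\}$ be smooth, with $F(z)=O(|z|^2)$ and $F(z_1,0)=|z_1|^2+O(|z_1|^3)$. Put $N=S\cap\{F_{\bar z_1}=0\}$. There is a smooth hypersurface with boundary $M$, whose boundary is a neighbourhood of $0$ in $S$, with the following properties.
\begin{enumerate}
\item[(i)] Near $0$, $M\setminus N$ is a disjoint union of closed embedded analytic discs. Each lies in a plane $z'={\rm const}$ and has boundary in $S\setminus N$. The diameter of the disc through $x$ tends to $0$ as $x\to0$.
\item[(ii)] Every smoothly embedded closed analytic disc which is attached to $S$, lies in a plane $z'={\rm const}$, and is contained in a sufficiently small neighbourhood of $0$, is one of these discs.
\end{enumerate}
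If $S$ is real-analytic, so is $M$.
\end{theorem}

To obtain this from \cite{Hu}, regard $z'$ as a point of $\R^{2n-4}\subset\C^{2n-4}$. Then $S$ becomes a real $(2n-2)$-manifold in $\C^{2n-2}$ with an elliptic complex tangent at $0$, and $z'$ is constant on every attached disc. The theorem does not assert that $M$ is Levi flat in $\C^n$.

A complex point is \emph{flat} if in suitable holomorphic coordinates centred there $S$ has the form
\begin{equation}\label{flat}
w=F(z)=Q(z)+O(|z|^3),\qquad Q=H+\Re h,
\end{equation}
where $H$ is a Hermitian form and $h$ is a holomorphic quadratic form. A complex point is \emph{non-degenerate} if the matrix $(F_{j\bar k})$ is invertible there.

\begin{theorem}[{\cite[Theorem 1.2]{FH}}]\label{fh}
Every non-degenerate complex point of a smooth nowhere minimal $S$ is flat.
\end{theorem}

The next result is due to Stout and Lupacciolu (see \cite{Lu1,Lu2} and \cite[Chapter 5]{St}).

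\begin{theorem}\label{cap}
Let $D\Subset\C^2$ be a strongly pseudoconvex domain with smooth boundary, $K\subset\bd D$ a compact set and $\widehat K$ its $\mathcal O(\overline D)$-hull. Every continuous CR function on $\bd D\setminus K$ has a continuous extension to $\overline D\setminus\widehat K$ which is holomorphic in $D\setminus\widehat K$.
\end{theorem}

Finally, by Tumanov's theorem \cite{Tu}, if $S$ is minimal at a CR point $p$, then the analytic discs attached to $S$ inside any given neighbourhood of $p$ cover a nonempty open subset of $\C^n$.

\subsection{Remarks about coverings}
The following lemma is a finite form of Kerner's theorem \cite{Ke}.

\begin{lemma}\label{cover}
Let $U,W\subset\C^2$ be domains containing a point $a$, with $W$ convex. Suppose that the germ at $a$ of every function in $\mathcal O(U)$ extends holomorphically to $W$. Let $\widetilde U$ be the universal covering of $U$, let $\tilde a\in\widetilde U$ lie over $a$, and let $C\subset W$ be a compact convex set containing $a$. Then there is a domain $U'\Subset\widetilde U$ containing $\tilde a$ such that the germ at $\tilde a$ of every function in $\mathcal O(U')$ extends holomorphically to a neighbourhood of $C$.
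\end{lemma}

\begin{proof}
For a Riemann domain $X$ over $\C^2$, let $\widehat X$ be its envelope of holomorphy. Let $d_X(x)$ be the radius of the largest ball, centred at the projection of $x$, over which $X$ has a section through $x$. A morphism $X\to Y$ of Riemann domains induces a morphism $\widehat X\to\widehat Y$. By Oka's theorem, $X=\widehat X$ if and only if $-\log d_X$ is plurisubharmonic (see \cite{JP}). Two sections over a connected open set are either equal or disjoint.

Exhaust $\widetilde U$ by domains $U_1\Subset U_2\Subset\cdots$ containing $\tilde a$, and let $E$ be the direct limit of the $\widehat U_j$. If two sections of $\widehat U_j$ over a ball meet in $E$, they meet, and hence coincide, in some $\widehat U_l$. So $E$ is Hausdorff and is a Riemann domain. Moreover,
\begin{itemize}
\item[$(*)$] a section of $E$ over a neighbourhood of a compact convex set comes, near that set, from a section of some $\widehat U_j$.
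\end{itemize}
Indeed, this holds on each of finitely many balls covering the set, and for large $j$ the local sections agree on the overlaps. By $(*)$, $-\log d_E$ is locally the decreasing limit of the pull-backs of the functions $-\log d_{\widehat U_j}$. Hence it is plurisubharmonic.

A deck transformation of $\widetilde U$ sends each $U_j$ into some $U_l$. Thus the deck group $\Gamma$ acts on $E$ by automorphisms over $\C^2$. The translates of a section over a ball are pairwise equal or disjoint, so $E'=E/\Gamma$ is a Riemann domain and $E\to E'$ is a covering. Sections over balls lift to $E$, so $d_{E'}$ pulls back to $d_E$. Therefore $E'$ is its own envelope of holomorphy.

The morphism $\widetilde U\to E$ descends to $U\to E'$, which extends to $\widehat U\to E'$. By hypothesis $\widehat U$ has a section over $W$ through $a$, and hence so does $E'$. As $W$ is simply connected, this section lifts to a section of $E$ through the image of $\tilde a$. By $(*)$, some $\widehat U_j$ has a section over a neighbourhood of $C$ through the image of $\tilde a$. Take $U'=U_j$.
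\end{proof}

\section{The case of a complex point}

Let $M$ be a hypersurface with boundary $S$ near $p\in S$. We say that $M$ is \emph{filled by small discs} at $p$ if, for each neighbourhood $B$ of $p$, all points of $M\setminus S$ close enough to $p$ lie on nonconstant analytic discs in $B$ attached to $S$.

\begin{theorem}\label{LOCAL}
Let $S\subset\C^n$, $n\ge3$, be a smooth nowhere minimal submanifold of the form \eqref{flat}. Suppose that $H$ has two positive or two negative eigenvalues. Then a neighbourhood of $0$ in $S$ is the boundary of a Levi flat hypersurface $M$ which is smooth up to the boundary and filled by small discs at $0$. If $S$ is real-analytic, so is $M$.
\end{theorem}

The hypersurface will be the one given by Theorem \ref{bishop}. We first study the situation obtained by rescaling.

\subsection{Perturbations of a quadric}
On $\C^2_\z$ consider the real polynomial
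$$P(\z)=H(\z)+\Re h(\z)+2\Re(b_1\z_1+b_2\z_2),\qquad (b_1,b_2)\ne0.$$
Here $H$ is a positive definite Hermitian form and $h$ is a holomorphic quadratic form, with $H(\z_1,0)=|\z_1|^2$ and $h(\z_1,0)=0$.

\begin{proposition}\label{model}
Let $F_k$ be smooth complex functions, defined on balls exhausting $\C^2$, which converge to $P$ with all derivatives on compact sets. Suppose that the graph of each $F_k$ is nowhere minimal and that $\p F_k/\p\bar\z_1(0)\ne0$. Then for large $k$ there are an open set $G_k$, contained in a fixed ball, and a function $\phi_k\in\mathcal O(G_k)$ with the following properties.
\begin{enumerate}
\item[(i)] Each nonempty slice $G_k(c)=\{\z_1:(\z_1,c)\in G_k\}$ is a smoothly bounded Jordan domain. On it $\phi_k$ is smooth up to the boundary and has boundary values $F_k$.
\item[(ii)] $0\in\bd G_k(0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a compact piece of $\{P=0\}$.}
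Since $H>0$, the sets $\{P\le s,\ \Re h\ge-s\}$ are compact. If $c$ is a critical point of $P$ with $P(c)=0$, Taylor's formula at $c$ gives $0=P(0)=H(c)+\Re h(c)$. Such points form a closed set not containing $0$. Hence there is $\e>0$ such that $\Re h(c)=-H(c)<-3\e$ for all of them.

Put $\Sigma_s=\{P=0,\ \Re h>-s\}$. Then $\overline{\Sigma}_{3\e}$ is compact and contains no critical point. It contains
$$\gamma=\{P=0,\ \z_2=0\}=\{|\z_1+\bar b_1|=|b_1|,\ \z_2=0\},$$
which is a circle through $0$ if $b_1\ne0$ and is the point $0$ otherwise.

Choose a vector field $Y$ near $\overline{\Sigma}_{3\e}$ with $YP=1$. If $b_1\neq0$, take it tangent to the lines $\z_2={\rm const}$ near $\gamma$. For small $\tau$, its flow identifies $\Sigma_{3\e}\times(-\tau,\tau)$ with an open set $T\Subset\{dP\ne0\}$ on which $P(x,t)=t$. For small $|t|$ we have
\begin{equation}\label{level}
\{P=t,\ \Re h>-\e\}\subset\Sigma_{2\e}\times\{t\}.
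\end{equation}

\emph{Step 2: developing the orbit through $0$.}
For large $k$, Lemma \ref{orbits} applies to $F_k$ on $T$, with $L=\overline{(F_k)_{\bar\z_2}}\,\p_{\z_1}-\overline{(F_k)_{\bar\z_1}}\,\p_{\z_2}$. The forms $\theta_k$ converge smoothly to a nonvanishing multiple of $dP$. So the orbits are locally graphs $t=\sigma(x)$, which we call plaques, and they have local first integrals converging to $P$.

By Theorem \ref{lewy} and compactness there are $r>0$ and $\delta\in(0,\tau)$ with the following property. Let $k$ be large, $x_0\in\Sigma_{2\e}$, and let $\sigma$ be a plaque near $x_0$ with $|\sigma|<\delta/2$. Then the restriction of $F_k$ to the plaque extends to a holomorphic function $\phi$ on
$$\{(x,t):\operatorname{dist}(x,x_0)<r,\ -\delta<t<\sigma(x)\},$$
smooth up to the plaque. The function $\Re(F_k-\phi)$ is strictly plurisubharmonic. The maximum principle on the discs of Theorem \ref{lewy} gives
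\begin{equation}\label{sign}
\Re(F_k-\phi)<0\ \text{ for }t<\sigma(x),\qquad \Re(F_k-\phi)=0\ \text{ for }t=\sigma(x).
\end{equation}

Let $\Sigma$ be the component of $\Sigma_{2\e}$ containing $0$, and $\widetilde\Sigma$ its universal covering, with base point $\tilde0$ over $0$. Fix a domain $\Lambda\Subset\widetilde\Sigma$ containing $\tilde0$. For large $k$, the orbit through $0$ lifts to a graph $t=\sigma_k(x)$ over $\Lambda$, and $\sigma_k\to0$ with all derivatives. To see this, cover $\overline\Lambda$ by finitely many small balls and join their centres to $\tilde0$ by fixed paths. The finitely many loops arising from the overlaps are contracted by fixed homotopies in $\widetilde\Sigma$. For large $k$ these paths and homotopies lift to the orbit, because the foliations converge to $\{t={\rm const}\}$.

By boundary uniqueness, the local extensions $\phi$ patch to a holomorphic function $\phi_k$ on the Riemann domain
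\begin{equation}\label{strip}
\{(x,t):x\in\Lambda,\ -\delta<t<\sigma_k(x)\}.
\end{equation}
The essential point is that $\delta$ does not depend on $\Lambda$.

\emph{Step 3: the case $b_1=0$.}
On a fixed neighbourhood of $0$ the functions $P_k=t-\sigma_k(x)$ converge smoothly to $P$, and $P(\z_1,0)=|\z_1|^2$. So for a small fixed $\eta$, large $k$ and small $|c|$, the set $\{|\z_1|<\eta:P_k(\z_1,c)<0\}$ is convex and relatively compact in $\{|\z_1|<\eta\}$, and $P_k(\cdot,c)$ is strongly convex. At $0$ we have $P_k=0$, and $\bar\p P_k$ is a nonzero multiple of $\bar\p F_k$. Hence $\p P_k/\p\bar\z_1(0)\neq0$, and the set with $c=0$ has $0$ on its boundary. We take these sets as the slices of $G_k$.

\emph{Step 4: the case $b_1\ne0$.}
We must show that the orbit closes up along $\gamma$. Put $U=\Sigma\times(-\delta,0)$, so that $\widetilde U=\widetilde\Sigma\times(-\delta,0)$. Take a convex increasing function $\chi$, vanishing on a long interval $[0,R^2]$, such that $P+\chi(|\z|^2)$ is an exhaustion of $\C^2$. Choose a regular value $t_0\in(-\delta,0)$ of this exhaustion for which \eqref{level} holds. Apply Theorem \ref{cap} to the components of $\{P+\chi(|\z|^2)<t_0\}$, with $K$ the part of the boundary where $\Re h\le-\e$. Since $\Re h\le-\e$ on $\widehat K$, every continuous CR function on $\{P=t_0,\ \Re h>-\e\}$ extends holomorphically to
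$$G=\{P<t_0,\ \Re h>-\e\}.$$

Fix $t_1\in(-\delta,t_0)$, and let $a\in U$ be the point $(x,t)=(0,t_1)$. The closed disc $C=\{\z_2=0,\ P\le t_1\}$ has boundary $\gamma\times\{t_1\}$. It lies in $G$, because $h=0$ on it. Let $W\subset G$ be a convex neighbourhood of $C$.

By \eqref{level}, $U$ meets $\{P=t_0,\ \Re h>-\e\}$ in a union of components. Given $\psi\in\mathcal O(U)$, extend its restriction by zero to the other components, and then extend holomorphically to $G$. The result agrees with $\psi$ near the segment $\{0\}\times[t_1,t_0)$. So the hypothesis of Lemma \ref{cover} holds.

Let $U'\Subset\widetilde U$ be given by that lemma, with $\tilde a=(\tilde0,t_1)$. Choose $\Lambda$ containing the closure of the projection of $U'$, and also the lift of $\gamma$ starting at $\tilde 0$. For large $k$ the domain \eqref{strip} contains $U'$. Thus the germ of $\phi_k$ at $\tilde a$ extends to a neighbourhood of $C$. In particular, it returns to itself when continued along $\bd C$.

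The two ends of the lift of $\gamma$ give two plaques $\sigma,\sigma'$ over a neighbourhood of $0$ in $\Sigma$, with extensions $\phi,\phi'$. We have just shown that $\phi=\phi'$ near $a$. Hence $\phi=\phi'$ on the connected set $\{-\delta<t<\min(\sigma,\sigma')\}$. Now \eqref{sign} forces $\sigma=\sigma'$.

Consequently $\sigma_k$ and $\phi_k$ are single valued over a neighbourhood of $\gamma$ in $\Sigma$. For small $|c|$, the line $\z_2=c$ cuts the graph of $\sigma_k$ transversally in a Jordan curve close to $\gamma$. The interior of this curve is the union of a disc close to $C$ and an annulus lying below the graph. The function $\phi_k$ is holomorphic near both, and the two definitions agree near $\bd C$. We take these interiors as the slices of $G_k$.
\end{proof}

\subsection{Levi flatness}

\begin{proof}[Proof of Theorem \ref{LOCAL}]
Replacing $w$ by $-w$ if necessary, we may assume that $H>0$ on a complex $2$-plane. The form $h$ has a nonzero null vector in that plane. After a linear change of $z$, the plane is spanned by the first two basis vectors $e_1,e_2$, and $Q(z_1,0)=|z_1|^2$. Let $M$ be given by Theorem \ref{bishop}. It remains to show that $M$ is Levi flat near $0$.

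Suppose that the Levi form of $M$ is nonzero at points $x_k\in M\setminus S$ with $x_k\to0$. Since $T^c_0M=\{w=0\}$, the space $T^c_{x_k}M$ projects isomorphically onto $\C^m_z$. A nonzero Hermitian form is nonzero on a dense set of vectors. So we can choose $e^k\to e_2$ such that the Levi form at $x_k$ does not vanish on the vector lying over $e^k$.

Let $\Delta_k$ be the disc of Theorem \ref{bishop} through $x_k$, and let $(a_k,F(a_k))\in\bd\Delta_k$. Then $a_k\to0$ and $F_{\bar z_1}(a_k)\ne0$. Consider the plane $\Pi_k=a_k+\C e_1+\C e^k$ and the function
$$\Phi_k(\z)=F(a_k+\z_1e_1+\z_2e^k).$$
The graph of $\Phi_k$ is nowhere minimal. Indeed, at a point where $\bar\p\Phi_k\ne0$, the plane $\Pi_k$ is transversal to the complex hyperplane $T^cS$. Hence it is transversal to a submanifold $O$ as in the definition, and $O\cap\Pi_k$ has the required property.

Put $R_k=|\bar\p\Phi_k(0)|$, so that $0<R_k\to0$. Define unit vectors $b^k$ by $\p\Phi_k/\p\bar\z_j(0)=R_k\,\overline{b^k_j}$. We may assume that $b^k\to b$. Set
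$$F_k(\z)=\frac{\Phi_k(R_k\z)-\Phi_k(0)-R_k\sum_j\frac{\p\Phi_k}{\p\z_j}(0)\z_j}{R_k^2}+b_1^k\z_1+b_2^k\z_2 .$$
The graph of $F_k$ is the image of the graph of $\Phi_k$ under a complex affine map. By Taylor's formula, $F_k$ converges with all derivatives on compact sets to
$$Q(\z_1e_1+\z_2e_2)+2\Re(b_1\z_1+b_2\z_2).$$
So Proposition \ref{model} applies.

In the original coordinates, the graph of $\phi_k$ becomes a complex surface $V_k$ which is a graph over an open subset of $\Pi_k$. It is a union of embedded discs attached to $S$ and lying in planes $z'={\rm const}$. Their boundaries tend to $0$ as $k\to\infty$, and hence so do the discs. By Theorem \ref{bishop}(ii), $V_k\subset M$ for large $k$. The disc with $\z_2=0$ has $(a_k,F(a_k))$ on its boundary, so it is $\Delta_k$.

Thus $x_k\in V_k\subset M$, and the Levi form of $M$ vanishes on $T_{x_k}V_k$. This plane contains the vector over $e^k$, a contradiction.
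\end{proof}

\begin{corollary}\label{cor}
Let $S$ be smooth and nowhere minimal. The conclusion of Theorem \ref{LOCAL} holds at a complex point $p$ in each of the following cases:
\begin{enumerate}
\item[(i)] $n\ge4$ and $p$ is non-degenerate;
\item[(ii)] $n\ge3$ and $S$ lies in a strongly pseudoconvex hypersurface.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (ii), $p$ is non-degenerate by \eqref{def}. So in both cases $p$ is flat, by Theorem \ref{fh}. In case (i), $H$ has at least three nonzero eigenvalues. In case (ii), $H$ is definite, again by \eqref{def}.
\end{proof}

\begin{example}\label{oneone}
The conclusion may fail at a non-degenerate point of signature $(1,1)$ in $\C^3$, even one with an elliptic direction. We adapt an example from \cite[Section 2]{LNR1}. Let $\chi(s)=e^{-1/s}$ for $s>0$ and $\chi(s)=0$ for $s\le0$. Define $S$ by
$$w=t+\chi(t)/z_1-\chi(-t)/z_2,\qquad t=|z_1|^2-|z_2|^2.$$
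The right-hand side is smooth, since $|z_1|^2\ge t$ and $|z_2|^2\ge-t$. Near $0$ the only complex point is $0$, and $t$ is a real CR function. So $S$ is nowhere minimal.

Suppose that $S$ bounds a smooth Levi flat hypersurface near $0$. Its leaves near $0$ are locally graphs $w=\phi(z)$ with $|d\phi|\le1$. They meet $S\setminus\{0\}$ transversally along the orbits $t=s$. By connectedness they all lie over the same side of these orbits. By the symmetry $(z_1,z_2,w)\mapsto(z_2,z_1,-w)$, we may assume that this side is $\{t<s\}$.

For small $s>0$, the leaf issuing from $z=(\sqrt s,0)$ is then $w=s+\chi(s)/z_1$. Follow it over $z_2=0$ as $z_1$ decreases from $\sqrt s$ to $0$. It does not meet $S$ again, and the bound on $d\phi$ keeps it near the origin. So it continues over the whole segment. But its slope $\chi(s)/z_1^2$ is unbounded, a contradiction.
\end{example}

\section{The case of graph}

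Let $\Om\subset\C^m_z\times\R_u$ be a bounded domain with smooth boundary such that $D=\Om\times i\R_v$ is strongly pseudoconvex. Fix a defining function $\rho(z,u)$ of $\Om$ which is strictly plurisubharmonic near $\bd D$. Let $g\colon\bd\Om\to\R_v$ be smooth, and let $S\subset\bd D$ be its graph.

\begin{theorem}\label{MAIN}
For $n\ge3$ the following are equivalent.
\begin{enumerate}
\item[(a)] $S$ is nowhere minimal at its CR points.
\item[(b)] $g$ extends to a continuous function $f\colon\overline\Om\to\R$ whose graph over $\Om$ contains a germ of complex hypersurface through each of its points.
\item[(c)] $g$ extends to a function $f\in C^\infty(\overline\Om)$ with Levi flat graph.
\end{enumerate}
The function in {\rm(b)} is unique, and therefore smooth on $\overline\Om$. It is real-analytic on $\overline\Om$ if $\bd\Om$ and $g$ are real-analytic.
\end{theorem}

We call a smooth function with Levi flat graph a \emph{solution}. We construct one first near $\bd\Om$ and then in the interior.

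\subsection{Behaviour near $S$}

\begin{lemma}\label{max}
Let $f$ be continuous on a relatively open set $V\subset\overline\Om$. Suppose that its graph over $V\cap\Om$ contains a germ of complex hypersurface through each of its points. Let $X\subset V\times i\R$ be a compact set such that $v=f$ on $X\cap\bd D$, and such that every point of $X\cap D$ is the centre of a nonconstant analytic disc in $X$. Then $X\subset{\rm graph}(f)$.
\end{lemma}

\begin{proof}
Suppose that $c=\max_X(v-f)>0$; a negative minimum is treated in the same way. The set $Z\subset X$ where the maximum is attained is a compact subset of $D$. Let $x\in Z$ have maximal Euclidean norm, and let $\Delta$ be a nonconstant disc in $X$ centred at $x$.

Choose a holomorphic function $\psi$ near $x$, with $\psi(x)=0$, whose zeros lie in the graph of $f+c$. For small $\e>0$ the function $\psi(z,w-i\e)$ has no zeros on $X$ in a fixed neighbourhood of $x$. By Hurwitz's theorem, $\psi$ vanishes on $\Delta$ near its centre. So this part of $\Delta$ lies in $Z$, which contradicts the choice of $x$.
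\end{proof}

Consider a nonconstant analytic disc attached to $S$ and contained in a small neighbourhood of a point of $S$. By the maximum principle for $\rho$, its interior lies in $D$. Hence Lemma \ref{max} applies to such a disc whenever $f=g$ on $V\cap\bd\Om$ and the disc lies over $V$.

\begin{proposition}\label{collar}
If $S$ is nowhere minimal, there is a solution $f_0$ on a neighbourhood of $\bd\Om$ in $\overline\Om$, smooth up to the boundary, with $f_0=g$ on $\bd\Om$. It is real-analytic if the data are.
\end{proposition}

\begin{proof}
Near each $p\in S$, the manifold $S$ bounds a smooth Levi flat hypersurface $M$ filled by small discs at $p$. At complex points this is Corollary \ref{cor}(ii).

At a CR point write $S$ as $w=F(z)$ in auxiliary coordinates. By \eqref{def} and Lemma \ref{orbits}, Theorem \ref{lewy} applies to a local first integral $\nu$ of the orbits, taken with the appropriate sign. From $F(z)=\phi(z,\nu(z))$ we get $\bar\p F=\phi_t\,\bar\p\nu$, so $\phi_t\ne0$ on the boundary. Hence $(z,t)\mapsto(z,\phi(z,t))$ is an embedding near $p$, and we take $M$ to be its image.

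We claim that $M$ is a graph in the original coordinates. Extend $g$ smoothly and put $\rho'=v-g(z,u)$. Extend $M$ smoothly across $S$, and let $r$ be a defining function of the extension. Since $r$ vanishes on $S=\{\rho=\rho'=0\}$, we can write $r=\alpha\rho'+\beta\rho$, with $\alpha(p),\beta(p)$ not both zero. Take $0\ne X\in T^{1,0}_pS$. Levi flatness gives
$$0=\Lev r(X)=\alpha(p)\Lev\rho'(X)+\beta(p)\Lev\rho(X).$$
As $\Lev\rho(X)>0$, it follows that $\p r/\p v(p)=\alpha(p)\ne0$. So $M$ is a smooth graph over one side of $\bd\Om$. This is the side of $\Om$, because the small discs lie in $\overline D$.

The germ of this solution is unique. Indeed, by Lemma \ref{max}, the graph of any other local solution with boundary values $g$ contains the small discs that fill $M$. The germs therefore form a section over $\bd\Om$ of the sheaf of solutions on $\overline\Om$. A section of a sheaf over a subset of a metric space extends to an open neighbourhood \cite[II, 3.3.1]{Go}, and this gives $f_0$. For real-analytic data all the local pieces are real-analytic.
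\end{proof}

\subsection{Extension to $\Om$}
For a solution $f$, the complex tangent spaces of the graph are given by $dw=\sum A_j\,dz_j$, where
$$A_j=\frac{2if_{z_j}}{1-if_u}.$$
We call $|A|$ the \emph{slope} of $f$. The Levi foliation projects to the foliation $du=\Re\sum A_j\,dz_j$ of the domain of $f$. Its plaques are the graphs $u=\Re\phi(z)$, where $w=\phi(z)$ is a local leaf. Along such a plaque $A=\p\phi/\p z$.

\begin{lemma}\label{unique}
Let $f_1,f_2$ be solutions near a point $q$. Suppose that the plaque of $f_1$ through $q$ contains points arbitrarily close to $q$ at which the germs of $f_1$ and $f_2$ agree. Then $f_1=f_2$ near $q$.
\end{lemma}

\begin{proof}
The leaves of both solutions near $q$ are graphs over a fixed small ball $B\subset\C^m$. Let $(z_*,t_*)$ be one of the given points, close to $q$. Let $w=\phi^j_t(z)$ be the leaf of $f_j$ with $\Re\phi^j_t(z_*)=t$. For $t$ near $t_*$ we have $\phi^1_t=\phi^2_t$ near $z_*$, hence on $B$. The corresponding plaques cover a neighbourhood of $q$.
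\end{proof}

\begin{lemma}\label{hartogs}
Let $\B\subset\C^m$ be a closed ball and $V$ a neighbourhood of a point $q=(z_0,u_0)$ with $z_0\in\bd\B$. Let $f$ be a solution of slope at most $A_0$ on $V\cap\{z\notin\B\}$. Then there is a solution of slope at most $A_0$ on a neighbourhood of $q$ which agrees with $f$ where $z\notin\B$. It is real-analytic if $f$ is.
\end{lemma}

\begin{proof}
Fix $\eta>0$ such that $V$ contains $\{|z-z_0|<2\eta,\ |u-u_0|<2\eta\}$. Let $G\subset\C^m\setminus\B$ be a one-sided neighbourhood of $z_0$ which is a half-ball of radius $\delta\ll\eta$ in a chart flattening $\bd\B$. Fix $z_*\in G$.

Since the slope is bounded, we can integrate $du=\Re\sum A_j\,dz_j$ over $G$ without leaving $V$. For $|t-u_0|<\eta$ we obtain leaves $w=\phi_t(z)$, $z\in G$, which are smooth in $(z,t)$ and satisfy $\Re\phi_t(z_*)=t$. For small $\delta$,
\begin{equation}\label{ineq}
\Re\frac{\p\phi_t}{\p t}>0,\qquad |\Re\phi_t-t|<\frac\eta4,\qquad \Big|\frac{\p\phi_t}{\p z}\Big|\le A_0 .
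\end{equation}

There is a ball $G'$ about $z_0$, with $G'\setminus\B\subset G$, such that every $\psi\in\mathcal O(G)$ extends holomorphically to $G\cup G'$. Indeed, choose affine coordinates with $z_0=0$ and $\C^m\setminus\B=\{|z|^2+2\Re z_m>0\}$. Take the Cauchy integral of $\psi$ in $z_1$ over a small fixed circle, with $z'$ near $0$. It agrees with $\psi$ where $\Re z_m>0$, and hence on the connected set $G'\setminus\B$.

The Cauchy integral preserves smooth or real-analytic dependence on $t$ and commutes with derivatives. The extension of $\psi$ takes no new values, as one sees by extending $1/(\psi-c)$. Apply this to $\p\phi_t/\p t$, to $\phi_t$, and to the linear combinations of the $\p\phi_t/\p z_j$. It follows that \eqref{ineq} holds on $G'$.

Thus $(z,t)\mapsto(z,\Re\phi_t(z))$ is a diffeomorphism of $G'\times\{|t-u_0|<\eta\}$ onto an open set containing $G'\times\{|u-u_0|<\eta/2\}$. The required solution is defined there by $f(z,\Re\phi_t(z))=\Im\phi_t(z)$.
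\end{proof}

\begin{proposition}\label{global}
Let $f_0$ be a solution on a neighbourhood of $\bd\Om$ in $\overline\Om$, smooth up to the boundary. Then there is a solution on $\overline\Om$ which agrees with $f_0$ near $\bd\Om$. It is real-analytic if $f_0$ is.
\end{proposition}

\begin{proof}
Choose $\e>0$ so that, on $\{-2\e\le\rho\le0\}$, the function $f_0$ is defined and $\rho$ is strictly plurisubharmonic. Let $A_0$ bound the slope of $f_0$ there. After a translation, $z\neq0$ on $\overline\Om$. Put
$$K=\{\rho\le-\e\}\subset\Om,\qquad K_c=K\cap\{|z|\le c\}.$$
Call $c\ge0$ \emph{admissible} if there is a solution $f_c$ on $\Om\setminus K_c$, of slope at most $A_0$, which equals $f_0$ on $\Om\setminus K$. In the real-analytic case we also require $f_c$ to be real-analytic. Large values of $c$ are admissible. Since $K_0=\varnothing$, it suffices to show that $0$ is admissible.

The solution $f_c$ is unique. Otherwise, consider the closure of the set where two such solutions differ. The function $|z|$ attains a maximum greater than $c$ on it, at some point $q\in K$. The plaque through $q$ contains points arbitrarily near $q$ with larger $|z|$. By Lemma \ref{unique} the two solutions agree near $q$, a contradiction. It follows that the infimum $c$ of the admissible values is admissible.

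Suppose that $c>0$, and put $Z=K\cap\{|z|=c\}$. For each $q=(z_0,u_0)\in Z$, Lemma \ref{hartogs} gives a solution $f^q$ near $q$ which agrees with $f_c$ on $\{|z|>c\}$. We claim that near $q$ it agrees with $f_c$ on all of $\Om\setminus K_c$. This is clear if $\rho(q)<-\e$.

If $\rho(q)=-\e$, restrict the leaf of $f_0$ through $q$ to a complex line through $z_0$ tangent to the sphere $\{|z|=c\}$. On the resulting complex curve $|z|>c$ except at $z_0$. Also $\rho$ is strictly subharmonic on the curve, so it exceeds $-\e$ at points arbitrarily near $q$. Near those points $f^q=f_c=f_0$. By Lemma \ref{unique}, $f^q=f_0$ near $q$, and the claim follows.

By the same lemma, any two of the $f^q$ have the same germ at each point of $Z$ where both are defined. So $f_c$ and the $f^q$ define a section over $(\Om\setminus K_c)\cup Z$ of the sheaf of solutions of slope at most $A_0$. This section extends to an open neighbourhood. By compactness, that neighbourhood contains $\Om\setminus K_{c'}$ for some $c'<c$. Then $c'$ is admissible, a contradiction.
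\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Propositions \ref{collar} and \ref{global} show that (a) implies (c), with a real-analytic $f$ for real-analytic data. Clearly (c) implies (b).

Assume (b). By Lemma \ref{max}, all small analytic discs attached to $S$ lie in the graph of $f$, which has empty interior in $\C^n$. By Tumanov's theorem, $S$ is not minimal at any CR point. This proves (a).

Finally, if $f_1$ and $f_2$ both satisfy (b), apply Lemma \ref{max} to $f_1$ and $X={\rm graph}(f_2)$. It gives $f_1=f_2$.
\end{proof}

Under the hypotheses of \cite{DTZ2}, uniqueness identifies $f$ with the Lipschitz function found there. The first two examples below lie outside the hypotheses of \cite{DTZ2} and \cite{FHYZ}. The third shows that strong pseudoconvexity is needed.

\begin{example}
Let $\Om$ be the unit ball and $g=\lambda\Im\sum z_j^2$, with $\lambda>0$. Then $S$ is nowhere minimal. In the coordinate $w'=w+1-\lambda\sum z_j^2$ it is given near $(z,w)=(0,-1)$ by
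$$w'=\tfrac12|z|^2-\lambda\Re\sum z_j^2+O(|z|^4).$$
This complex point is parabolic for $\lambda=1/2$ and hyperbolic for $\lambda>1/2$.
\end{example}

\begin{example}
Let $\Om=\{(\log|z_1|)^2+|z'|^2+u^2<1\}$ and $f=u\tan(\log|z_1|)$. The leaves of the graph are $w=t\exp(i\log z_1)$, $t\in\R$. They are transversal to $\bd D$, so $S$ has no complex points. For $t\ne0$ they spiral towards $\{w=0\}$. Thus the CR orbits need not be compact and, unlike in \cite{DTZ2}, the leaves need not be single valued graphs over domains of $\C^{n-1}$.
\end{example}

\begin{example}\label{weak}
Let $\Om=\{|z|^4+u^2<1\}$ and $g=|z|^2$ (compare \cite[Section 1]{LNR1}). The domain is convex, the data are real-analytic and $S$ is nowhere minimal. Lemma \ref{max} does not use pseudoconvexity, so the only function satisfying (b) is $f=\sqrt{1-u^2}$. It is not even Lipschitz.
\end{example}

\end{document}
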